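# The multivariate log-concave maximum likelihood estimator in sup-norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the convergence of the log-concave maximum likelihood estimator on $\mathbb R^d$, at a point and uniformly on compact sets. Its global risk is well understood, but sharp local rates were available only for $d=1$. Suppose that the Hessian of the log-density is bounded and uniformly negative definite near the set of interest. We prove that for $d\le3$ the estimator attains the minimax rates, $n^{-2/(d+4)}$ at a point and $(\log n/n)^{2/(d+4)}$ in sup-norm. For $d=4$ it is minimax up to a logarithmic factor. For $d\ge5$ its worst-case sup-norm rate is exactly $n^{-1/d}$, which is polynomially suboptimal. We also find the rate exponent for every Hölder smoothness between $1$ and $2$, and we obtain the same upper bounds for convex regression. The proof adapts an argument developed by Naulet for posterior distributions.

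## 1. Introduction

Let $X_1,\dots,X_n$ be independent points of $\mathbb R^d$ with a log-concave density $f_0=e^{-u_0}$. Maximizing the likelihood over all log-concave densities gives an estimator $\hat f=e^{-\hat u}$ that needs no tuning parameter (Cule, Samworth and Stewart, 2010). We ask how close $\hat f$ is to $f_0$ at a given point, and uniformly on a compact set.

The global theory of this maximum likelihood estimator (MLE) is essentially complete. Up to logarithms, its squared Hellinger risk has the minimax order $n^{-2/(d+1)}$ for $d\ge2$. This is due to Kim and Samworth (2016) for $d\le3$, and to Kur, Dagan and Rakhlin (2019) for $d\ge4$, after work of Carpenter et al. (2018). Feng et al. (2021) obtain faster global rates for special densities. For the closely related least squares estimator (LSE) of a convex regression function, Kur et al. (2024) show that the global risk is suboptimal when $d\ge5$.

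Local behaviour is well understood on the line. Dümbgen and Rufibach (2009) prove the uniform rate $(\log n/n)^{\beta/(2\beta+1)}$ for log-densities of smoothness $\beta\in[1,2]$. Balabdaoui, Rufibach and Wellner (2009) find the pointwise limit law. The corresponding results for regression are due to Mammen (1991), Groeneboom, Jongbloed and Wellner (2001) and Dümbgen, Freitag and Jongbloed (2004). These proofs rely on the ordered knots of a piecewise linear function of one variable.

Much less is known for $d\ge2$. Both estimators are locally uniformly consistent (Cule and Samworth, 2010; Seijo and Sen, 2011; Lim and Glynn, 2012). To our knowledge, the only local rates come from interpolation. For twice differentiable $u_0$, convexity turns an $L^2$ error $\varepsilon$ into a uniform error $\varepsilon^{4/(d+4)}$. In the plane this gives about $n^{-2/9}$, whereas the minimax rate is about $n^{-1/3}$.

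A similar polynomial loss appears in Bayesian nonparametrics when sup-norm rates are deduced from global arguments (Giné and Nickl, 2011). Naulet (2018) avoids it for priors with independent wavelet coefficients. He classifies parameters by the set of coefficients that are too far from the truth. He then compares each class with parameters in which only those coefficients have been corrected. The other coefficients cancel from the likelihood ratio, up to an interaction term, and tests with polynomially small errors suffice.

We carry this idea over to estimation under a convexity constraint. When $u_0$ has a bounded and uniformly positive definite Hessian near a compact set $\mathcal K$, we prove that
$$
\sup_{\mathcal K}|\hat f-f_0|=O_P(r_n),\qquad
r_n=\begin{cases}(\log n/n)^{2/(d+4)},& d\le3,\\ n^{-1/4}(\log n)^{1/2},& d=4,\\ n^{-1/d},& d\ge5.\end{cases}\tag{1.1}
$$
The first rate is minimax. The third is not, but we show that the MLE cannot do better in the worst case.

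The main difficulty is that a convex function cannot be corrected at will on a small set. Our central result constructs a local correction that preserves convexity and outweighs the noise on its own support.

Several ingredients have precedents. Local perturbations drive the univariate proofs cited above, and also the analysis of Lipschitz least squares by Schmidt-Hieber and Zamolodtchikov (2024). Sections and convex envelopes are standard tools for the Monge–Ampère equation (Gutiérrez, 2001). Lemma 3.2 is a version of the doubling lemma of Poláčik, Quittner and Souplet (2007). The lower bound for the MLE uses the observation, exploited by Kur et al. (2024), that there are few convex functions close to a piecewise affine one.

## 2. Estimation under a convexity constraint

### 2.1. The estimators

For $n\ge d+1$ the log-concave MLE exists and is unique almost surely. The function $\hat u$ is convex, and it is finite exactly on the convex hull of the data.

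In convex regression we observe independent copies of $(X,Y)$, where $Y=u_0(X)+\xi$ and $u_0$ is convex. The LSE minimizes $\sum_i(Y_i-u(X_i))^2$ over convex $u$. We again write $\hat u$ for the largest minimizer.

### 2.2. Classes of densities

Fix a bounded open convex set $\Omega\subset\mathbb R^d$ and a compact set $\mathcal K\subset\Omega$ with non-empty interior. A *tangent* of a convex function $u$ at $x$ is an affine function $\ell\le u$ with $\ell(x)=u(x)$.

**Definition 2.1.** Let $1\le\beta\le2\le q<\infty$ and $\Lambda\ge1$. The class $\Sigma(\beta,q,\Lambda)$ consists of the log-concave densities $f_0=e^{-u_0}$ on $\mathbb R^d$ such that $|u_0|\le\Lambda$ on $\Omega$ and
$$
\Lambda^{-1}|y-x|^q\le u_0(y)-\ell(y)\le\Lambda|y-x|^\beta\tag{2.1}
$$
for all $x,y\in\Omega$ and every tangent $\ell$ of $u_0$ at $x$.

Nothing other than log-concavity is required outside $\Omega$. The case $\beta=q=2$ covers every log-concave density whose logarithm is $C^2$ with negative definite Hessian near $\overline\Omega$. Larger $q$ allows the Hessian to degenerate, and $\beta=1$ allows kinks.

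### 2.3. Rates and optimality under supremum loss

Write $\|g\|_{\mathcal K}=\sup_{\mathcal K}|g|$. Let $\rho_n=n^{-2/(d+4)}$ for $d\le3$ and $\rho_n=r_n$ for $d\ge4$. We state the results for $\hat u$. Since $|u_0|\le\Lambda$ on $\Omega$, the same rates hold for $\hat f$.

**Theorem 2.1.** *Let $\Sigma=\Sigma(2,2,\Lambda)$. There are $M_0,c,C>0$ such that the MLE satisfies the following for every $M\ge M_0$.*

1. *As $n\to\infty$, $\ \sup_{f_0\in\Sigma}\Pr(\|\hat u-u_0\|_{\mathcal K}>Mr_n)\to0$.*
2. *At a point,*
$$
\limsup_{n\to\infty}\ \sup_{f_0\in\Sigma}\ \sup_{x\in\mathcal K}\ \Pr\big(|\hat u(x)-u_0(x)|>M\rho_n\big)\le C\exp(-cM^{(d+4)/2}).
$$
3. *The bound in item 2 also holds for the event that some subgradient of $\hat u$ at $x$ is farther than $C(M\rho_n)^{1/2}$ from $\nabla u_0(x)$. If the mode of $f_0$ lies in $\mathcal K$, it holds for the event that some mode of $\hat f$ is farther than $C(M\rho_n)^{1/2}$ from it.*

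In particular, the MLE locates the mode at rate $n^{-1/(d+4)}$ for $d\le3$. To treat general smoothness, put
$$
\alpha=\min\Big\{\frac{\beta}{2\beta+d},\ \frac{2\beta}{d(\beta+2)}\Big\},\qquad a=2(d+1)(d+2).
$$
The first term in the minimum is the smaller one for $d\le3$, and the two are equal for $d=4$.

**Theorem 2.2.** *For all $\beta,q,\Lambda$, the MLE satisfies*
$$
\sup_{f_0\in\Sigma(\beta,q,\Lambda)}\Pr\big(\|\hat u-u_0\|_{\mathcal K}>(\log n)^{a+2}n^{-\alpha}\big)\to0 .
$$

The next theorem shows that the exponent $\alpha$ is exact in every dimension.

**Theorem 2.3.** *Fix $\beta,q$ and let $\Sigma=\Sigma(\beta,q,\Lambda)$ with $\Lambda$ large enough. There is $c>0$ such that the following hold for all large $n$.*

1. *Fix an interior point $x$ of $\mathcal K$. Every estimator $\bar u$ satisfies $\sup_\Sigma\Pr(|\bar u(x)-u_0(x)|\ge cn^{-\beta/(2\beta+d)})\ge c$. If $\beta=2$, it also satisfies $\sup_\Sigma\Pr(\|\bar u-u_0\|_{\mathcal K}\ge c(\log n/n)^{2/(d+4)})\ge c$.*
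2. *If $d\ge5$, the MLE satisfies $\sup_\Sigma\Pr(\|\hat u-u_0\|_{\mathcal K}\ge cn^{-\alpha})\ge3/4$.*

Item 1 is routine and is included for completeness. Kernel estimators attain the rate $(\log n/n)^{\beta/(2\beta+d)}$ on these classes. Thus the MLE is minimax in sup-norm, up to logarithms, if and only if $d\le4$.

**Theorem 2.4.** *In convex regression, let $\xi$ be centred Gaussian and independent of $X$. Suppose that $X$ has convex support and a density that is bounded above and away from zero on $\Omega$. Suppose also that $u_0$ satisfies (2.1) and $\mathbb E\,u_0(X)^2<\infty$. Then the LSE satisfies $\|\hat u-u_0\|_{\mathcal K}=O_P((\log n)^{a+2}n^{-\alpha})$. If $\beta=q=2$, then $\|\hat u-u_0\|_{\mathcal K}=O_P(r_n)$, and $\hat u(x)-u_0(x)=O_P(\rho_n)$ for each $x\in\mathcal K$.*

Section 3 explains the argument and states the central result, Theorem 3.1. Section 4 discusses its scope. We prove the upper bounds in Section 5, Theorem 3.1 in Section 6 and the lower bounds in Section 7. Section 8 contains the auxiliary proofs.

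## 3. Main ideas behind the upper bounds

### 3.1. Notations

We write $W=\hat u-u_0$, $P$ for the law of $X_1$, and $\mathbb P_n$ for the empirical measure. The closed Euclidean ball is $B(x,r)$, and $|A|$ is the volume of a set $A$. Unless stated otherwise, the constants $c,C>0$ depend only on $d,\beta,q,\Lambda,\Omega,\mathcal K$. With $\delta_0=\frac13\operatorname{dist}(\mathcal K,\Omega^c)$, let $\mathcal K_j$ be the closed $j\delta_0$-neighbourhood of $\mathcal K$, for $j=1,2$.

For $s\in\{1,\frac12,\frac14,\dots\}$, let $\mathcal D_s$ be the partition of $\mathbb R^d$ into dyadic cubes of side $s$. Let $J_s(A)$ be the number of these cubes that meet $A$.

For a parallelepiped $Q$, let $2Q$ be its concentric double. For a Borel set $E\subset Q$, define
$$
Z(Q,E)=\sup\big\{|(\mathbb P_n-P)(g\mathbf 1_E)|:\ g\text{ convex on }2Q,\ |g|\le1\big\},\qquad Z(Q)=Z(Q,Q).
$$
Finally, put
$$
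\kappa(N)=\begin{cases}N^{-1/2},&d\le3,\\ N^{-1/2}\log n,&d=4,\\ N^{-2/d},&d\ge5.\end{cases}
$$

### 3.2. Local repairs

A *repair* of $\hat u$ is a convex function $\tilde u$ that equals $\hat u$ outside a compact subset of the interior of $\{\hat u<\infty\}$. Convexity is a local property. So a finite convex function on a ball or cube, which equals $\hat u$ near the boundary, becomes a repair when it is extended by $\hat u$.

Let $\tilde u$ be a repair and $\psi=\hat u-\tilde u$. For $\lambda\in[0,1]$, the function $\hat fe^{\lambda\psi}$ is log-concave, and hence
$$
\lambda\,\mathbb P_n\psi-\log\int\hat fe^{\lambda\psi}\le0 .
$$
Letting $\lambda\downarrow0$ gives $\mathbb P_n\psi\le\int\psi\hat f$, that is,
$$
\int\psi\,(f_0-\hat f)\le(P-\mathbb P_n)\psi.\tag{3.1}
$$
Observations outside the support of $\psi$ have cancelled. Moreover, $f_0-\hat f$ has the sign of $W$. We therefore look for a repair such that $\psi W$ is mostly positive.

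### 3.3. Outline of the proof and intermediate results

The global theory is used only to enter a small uniform neighbourhood of $u_0$.

**Lemma 3.1.** *For $\eta>0$, let $\mathcal C_n=\{\sup_{\mathcal K_2}|W|\le\eta\}$. Then $\Pr(\mathcal C_n)\to1$, uniformly over $\Sigma(\beta,q,\Lambda)$.*

We next classify errors by their size and location. An error of size $t\in(0,1]$ has two length scales. The short one is the dyadic number $s=s(t)$ with $t^{1/\beta}/2<s\le t^{1/\beta}$. The long one is
$$
H=H(t)=4\sqrt{d\Lambda}\;t^{1/q}.
$$
Note that $H\ge4\sqrt d\,s$. Put $m=\lceil\log(H/s)\rceil\ge2$, which is bounded when $\beta=q=2$.

Call $(x_0,t)$ *critical* if the ball $\mathbb B=B(x_0,3H)$ lies in $\Omega$ and
$$
|W(x_0)|=t,\qquad |W|\le2t\ \text{ on }\mathbb B .
$$

**Lemma 3.2.** *There is $\eta\in(0,1]$ such that the following holds on $\mathcal C_n$. For every $x\in\mathcal K_1$ with $W(x)\ne0$, there is a critical pair $(x_0,t)$ with $t\ge|W(x)|$ and $\mathbb B\subset\mathcal K_2\cap B(x,CH(t))$.*

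We fix this $\eta$ from now on. The central result is deterministic.

**Theorem 3.1.** *For each $L\ge1$ there is $c_1=c_1(d,\Lambda,L)>0$ with the following property. Let $u_0$ satisfy (2.1), let $\hat u$ be any convex function, and let $(x_0,t)$ be critical. Let $\mu$ be a measure on $\mathbb B$ such that*

- *$\mu(Q)\le Ls^d$ for every $Q\in\mathcal D_s$ contained in $\mathbb B$;*
- *$\mu(B)\ge|B|/L$ for every ball $B\subset\mathbb B$ of radius at least $c_1m^{-(d+2)}s$.*

*Then there is a repair $\tilde u\ne\hat u$ with $|\tilde u-u_0|\le2t$ on $\mathbb B$, such that $\psi=\hat u-\tilde u$ vanishes outside $B(x_0,2H)$ and*
$$
\int\psi W\,d\mu\ \ge\ c_1m^{-a}\,t^2s^d\,J_s(\{\psi\ne0\}).\tag{3.2}
$$

The gain in (3.2) is proportional to the number of cubes touched by the repair. By (3.1), the noise in at least one of them must be large. To quantify this, put $\bar m(s)=1$ if $\beta=q=2$, and $\bar m(s)=\log(e/s)$ otherwise. For a small constant $c_2\in(0,1]$, call a cube $Q\in\mathcal D_s$ contained in $\Omega$ *noisy* if
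$$
Z(Q)\ge\theta(s)\,s^d,\qquad \theta(s)=c_2\,s^\beta\,\bar m(s)^{-a}.
$$

**Corollary 3.1.** *The following holds on $\mathcal C_n$ if $c_2$ is small enough. Whenever $x\in\mathcal K_1$ and $|W(x)|\ge t>0$, there is a noisy cube of some side $s\ge t^{1/\beta}/2$ contained in $B(x,Cs^{\beta/q})$.*

It remains to test the cubes one at a time.

**Lemma 3.3.** *There is $c>0$ such that, for all $Q\in\mathcal D_s$ contained in $\Omega$ and all $\theta\in(0,1]$ with $\kappa(ns^d)\le c\theta$,*
$$
\Pr\big(Z(Q)\ge\theta s^d\big)\le2\exp(-cns^d\theta^2).
$$

## 4. Discussion

**Comparison with the Bayesian argument.** As in Naulet (2018), we start from consistency, sort the errors by where they occur, and compare with a parameter corrected only there. For $d\le3$, our tests at the scale of (1.1) also have only polynomially small errors. In his setting, prior independence makes the correction available at no cost, and the work lies in bounding a covariance between corrected and uncorrected coefficients. Here the correction has to be constructed. The counterpart of his covariance term is the region where convexity forces $\psi$ and $W$ to have opposite signs.

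**Suboptimality when $d\ge5$.** In high dimension a convex function can fit the noise at the scale of the spacings between observations, and it needs curvature in every direction to do so. Near a sharp vertex, the likelihood gains more by rounding the vertex and fitting noise than it loses through bias. Section 7 makes this precise with densities that depend on $n$. We make no claim that the rate $n^{-1/d}$ is exact at a fixed smooth density.

**What remains open.** For $d=4$ and $\beta=q=2$, our sup-norm bounds differ by a factor $(\log n)^{1/4}$. The power of the logarithm in Theorem 2.2 is not optimized. The lower bound in (2.1) keeps the repairs inside $\Omega$, so densities with exactly flat directions are not covered. Dümbgen and Rufibach need no such condition for $d=1$. Finally, we prove tightness at the minimax rate for $d\le3$, but not convergence in law.

## 5. Proofs of the upper bounds

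**Proof of Corollary 3.1.** Let $(x_0,t')$ be the critical pair given by Lemma 3.2, so that $t'\ge t$. Let $s,H,m$ refer to $t'$. By the mean value theorem, $f_0-\hat f=\omega W$ on $\mathcal K_2$, where $e^{-\Lambda-1}\le\omega\le e^{\Lambda+1}$. Apply Theorem 3.1 with $\mu(dy)=\omega(y)\,dy$ and $L=e^{\Lambda+1}$.

Let $Q\in\mathcal D_s$ meet $\{\psi\ne0\}$ at a point $y$, and let $\ell$ be a tangent of $u_0$ at $y$. Then $2Q\subset B(y,\frac32\sqrt d\,s)\subset\mathbb B$. By (2.1), the convex functions $\hat u-\ell$ and $\tilde u-\ell$ are bounded by $Ct'$ on $2Q$. Their difference is $\psi$, so
$$
|(\mathbb P_n-P)(\psi\mathbf 1_Q)|\le Ct'Z(Q).
$$
Sum this over the $J_s(\{\psi\ne0\})$ cubes, and use (3.1) and (3.2). One of the cubes must satisfy $Z(Q)\ge cm^{-a}t's^d$.

This cube is noisy for small $c_2$, because $t'\ge s^\beta$ and $m\le C\bar m(s)$. It lies in $B(x,CH)$, and $H\le Cs^{\beta/q}$. ∎

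**Proof of Theorem 2.1.** Here $\theta(s)=c_2s^2$. In each of the three ranges of $d$, the condition $\kappa(ns^d)\le c\,\theta(s)$ holds as soon as $s^2\ge C\rho_n$. For such $s$, Lemma 3.3 gives
$$
\Pr(Q\text{ is noisy})\le2\exp(-cns^{d+4}),\qquad Q\in\mathcal D_s.\tag{5.1}
$$

For item 1, take $t=Mr_n$. The set $\Omega$ contains at most $Cn$ dyadic cubes of side at least $\sqrt t/2$. Since $nr_n^{(d+4)/2}\ge\log n$, Corollary 3.1 and (5.1) give
$$
\Pr(\|W\|_{\mathcal K}>t)\le\Pr(\mathcal C_n^c)+Cn\exp(-cM^{(d+4)/2}\log n).
$$
This tends to zero when $M$ is large.

For item 2, take $t=M\rho_n$ and $V=B(x,2\sqrt{\Lambda t})$. For large $n$ we have $V\subset\mathcal K_1$. If $\mathcal C_n$ holds and $\sup_V|W|>t$, there is a noisy cube of some side $s\ge\sqrt t/2$ inside $B(x,Cs)$. For each $s$ there are at most $C$ candidates. Since $n\rho_n^{(d+4)/2}\ge1$, summing (5.1) over dyadic $s$ gives
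$$
\Pr\Big(\sup_V|W|>t\Big)\le\Pr(\mathcal C_n^c)+C\exp(-cM^{(d+4)/2}).
$$

For item 3, suppose that $\sup_V|W|\le t$. If $p$ is a subgradient of $\hat u$ at $x$ and $e$ is a unit vector, then
$$
\sqrt t\;p\cdot e\le\hat u(x+\sqrt t\,e)-\hat u(x)\le\sqrt t\;\nabla u_0(x)\cdot e+(\Lambda+2)t.
$$
Hence $|p-\nabla u_0(x)|\le(\Lambda+2)\sqrt t$.

If $x$ is the mode of $f_0$, then $\hat u\ge u_0(x)+3t>\hat u(x)$ on the boundary of $V$. By convexity, every minimizer of $\hat u$ lies in $V$. ∎

**Proof of Theorem 2.2.** Take $t=(\log n)^{a+2}n^{-\alpha}$ and a dyadic $s\ge t^{1/\beta}/2$. For large $n$ we have $s\ge n^{-\alpha/\beta}$ and $\bar m(s)\le C\log n$. By the definition of $\alpha$,
$$
\kappa(ns^d)\le n^{-\alpha}\log n,\qquad \theta(s)\ge c\,n^{-\alpha}(\log n)^2,\qquad ns^d\theta(s)^2\ge c(\log n)^4 .
$$
Lemma 3.3 therefore applies to each of the at most $Cn$ relevant cubes. The probability that any of them is noisy is at most $Cn\exp(-c(\log n)^4)$. Corollary 3.1 and Lemma 3.1 complete the proof. ∎

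**Proof of Theorem 2.4.** Constants may now depend on the law of $(X,Y)$. Under the stated assumptions, $\hat u\to u_0$ almost surely, uniformly on compact subsets of the interior of the support of $X$ (Seijo and Sen, 2011). This replaces Lemma 3.1.

Differentiating the sum of squares along $\hat u-\lambda\psi$ at $\lambda=0$ replaces (3.1) by
$$
\mathbb P_n(\psi W)\le\frac1n\sum_i\xi_i\psi(X_i).
$$
We thus use $\mu=\mathbb P_n$. By Chernoff's bound, with probability tending to one, $c|Q|\le\mathbb P_n(Q)\le C|Q|$ for all dyadic cubes $Q\subset\Omega$ of volume at least $(\log n)^2/n$. We need only critical pairs with $t\ge n^{-\alpha}$. For these, $s\ge n^{-\alpha/\beta}/2$ with $\alpha/\beta<1/d$, and $m\le C\log n$. So $\mu$ meets the hypotheses of Theorem 3.1.

Redefine $Z(Q)$ as the supremum of $|n^{-1}\sum_i\xi_i(g\mathbf 1_Q)(X_i)|$ over the same functions $g$. Lemma 3.3 remains true, as shown in Section 8. The three preceding proofs now apply without further change. ∎

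## 6. Proof of Theorem 3.1

### 6.1. Two counting lemmas

Write $J=J_s$. In this section, constants depend only on $d,\Lambda,L$.

**Lemma 6.1.** *For a bounded set $A$, a point $z$ and $\lambda\in(0,1]$, we have $J(z+\lambda(A-z))\ge(\lambda/3)^dJ(A)$.*

*Proof.* Dilate by $1/\lambda$ about $z$ the cubes that meet the contracted set. The dilated cubes cover $A$, and each meets at most $(\lambda^{-1}+2)^d\le(3/\lambda)^d$ cubes of $\mathcal D_s$. ∎

**Lemma 6.2.** *Let $\tilde u$ be convex with $|\tilde u-u_0|\le2t$ on $\mathbb B$, and put $\psi=\hat u-\tilde u$. Let $E\subset B(x_0,2H)$ and $\theta\in(0,1]$. Suppose that at every point of $E$, the numbers $\psi$ and $W$ have the same sign and absolute value at least $\theta t$. Then*
$$
\int(\psi W)_+\,d\mu\ge c\,\theta^{d+2}t^2s^dJ(E).
$$
*The lower bound on $\mu$ is used only for balls of radius $\theta s/(2C_1)$, where $C_1=C_1(d,\Lambda)\ge1$.*

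*Proof.* Let $x\in E$ and let $\ell$ be a tangent of $u_0$ at $x$. On $B(x,2s)\subset\mathbb B$, the convex functions $u_0-\ell$, $\hat u-\ell$ and $\tilde u-\ell$ are bounded by $(4\Lambda+2)t$. Hence $\psi$ and $W$ are $(C_1t/s)$-Lipschitz on $B(x,s)$. It follows that $\psi W\ge\theta^2t^2/4$ on $B(x,\theta s/(2C_1))$.

Choose one point of $E$ in each cube that meets $E$. Keep the largest class of cubes whose integer coordinates have the same parities. This leaves at least $2^{-d}J(E)$ points at mutual distances greater than $s$. The corresponding balls are disjoint, and we sum over them. ∎

Let $\delta=c_*m^{-(d+2)}$, where $c_*\in(0,1/8]$ is chosen in Section 6.3. We distinguish two cases, according to whether $W\le-\delta t$ somewhere on $B(x_0,H)$.

### 6.2. The case where $\hat u$ is too low somewhere

Suppose that $W(z)\le-\delta t$ for some $z\in B(x_0,H)$. Let $\ell$ be a tangent of $u_0$ at $z$, and put
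$$
\tilde u=\max(\hat u,\ell)\ \text{ on }\mathbb B,\qquad S=\{y\in\mathbb B:\ u_0(y)-\ell(y)\le2t\}.
$$
Since $\hat u\ge u_0-2t$ on $\mathbb B$, the set $\{\psi\ne0\}=\{\hat u<\ell\}$ is contained in $S$. By (2.1), $S\subset B(z,H)\subset B(x_0,2H)$. Thus $\tilde u$ extends to a repair.

Because $\ell\le u_0$, we have $|\tilde u-u_0|\le2t$ on $\mathbb B$. For the same reason, $W\le\psi<0$ wherever $\psi\ne0$. In particular, $\psi W\ge0$ everywhere.

The convex function $\hat u-\ell$ is at most $-\delta t$ at $z$, and at most $4t$ on $S$. On $E=z+\frac\delta{10}(S-z)$ it is therefore at most
$$
-\Big(1-\frac\delta{10}\Big)\delta t+\frac{4\delta t}{10}\le-\frac{\delta t}2 .
$$
Lemma 6.2 with $\theta=\delta/2$, followed by Lemma 6.1, gives
$$
\int\psi W\,d\mu\ge c\,\delta^{d+2}t^2s^dJ(E)\ge c\,\delta^{2d+2}t^2s^dJ(S).
$$
Since $(d+2)(2d+2)=a$, this proves (3.2).

### 6.3. The case where $\hat u$ is too high at the centre

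Suppose now that $W>-\delta t$ on $B(x_0,H)$. Then $W(x_0)=t$. For $\tau\in[t/4,t/2]$, define on the interior of $\mathbb B$
$$
\tilde u_\tau=\sup\big\{\ell:\ \ell\text{ affine},\ \ \ell\le\hat u\text{ on }\mathbb B,\ \ \ell(x_0)\le u_0(x_0)+\tau\big\}.
$$
Put $\psi_\tau=\hat u-\tilde u_\tau$ and $S_\tau=\{\psi_\tau>0\}$.

Every tangent of $u_0-2t$ is admissible in the supremum. Hence $u_0-2t\le\tilde u_\tau\le\hat u$ and $0\le\psi_\tau\le4t$. The sets $S_\tau$ decrease as $\tau$ increases, and all of them contain $x_0$.

*The repair is local.* Let $H\le|y-x_0|<3H$, let $y'=(x_0+y)/2$, and let $\ell$ be a tangent of $\hat u$ at $y$. Applying (2.1) at $y'$ gives
$$
u_0(x_0)+u_0(y)-2u_0(y')\ge2\Lambda^{-1}(H/2)^q\ge8t .
$$
Consequently
$$
\ell(x_0)=2\ell(y')-\hat u(y)\le2\hat u(y')-\hat u(y)\le2u_0(y')-u_0(y)+6t\le u_0(x_0).
$$
So $\ell$ is admissible and $\psi_\tau(y)=0$. Thus $S_\tau\subset B(x_0,H)$, and $\tilde u_\tau$ extends to a repair.

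*The repair is large on a contracted copy of a smaller support.* Let $\tau<\tau'$, $y\in S_{\tau'}$ and $y'=(x_0+y)/2$. A tangent $\ell$ of $\hat u$ at $y$ cannot be admissible at level $\tau'$. Hence $\ell(x_0)>u_0(x_0)+\tau'$, and
$$
\hat u(y')\ge\ell(y')>\tfrac12\big(\hat u(y)+u_0(x_0)+\tau'\big).
$$
On the other hand, convexity gives
$$
\tilde u_\tau(y')\le\tfrac12\big(\hat u(y)+u_0(x_0)+\tau\big),\qquad u_0(y')\le\tfrac12\big(u_0(y)+u_0(x_0)\big).
$$
Subtracting, we obtain
$$
\psi_\tau(y')\ge\frac{\tau'-\tau}2,\qquad W(y')\ge\frac{W(y)+\tau'}2\ge\frac t{16}.\tag{6.1}
$$

*Choice of the level.* Let $\tau_j=t/4+jt/(4m)$ for $0\le j\le m$. The numbers $J(S_{\tau_j})$ are non-increasing in $j$. They lie between $1$ and $(2H/s+2)^d\le e^{2dm}$. So for some $j<m$,
$$
J(S_{\tau_j})\le e^{2d}J(S_{\tau_{j+1}}).
$$
Take $\tilde u=\tilde u_{\tau_j}$, $\psi=\psi_{\tau_j}$ and $E=x_0+\frac12(S_{\tau_{j+1}}-x_0)$.

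By (6.1), both $\psi$ and $W$ are at least $t/(8m)$ on $E$. Lemmas 6.1 and 6.2 give
$$
\int(\psi W)_+\,d\mu\ge c'm^{-(d+2)}t^2s^dJ(S_{\tau_j}),
$$
where $c'$ does not depend on $c_*$. On $S_{\tau_j}$ we have $0<\psi\le4t$ and $W>-\delta t$, so
$$
\int(\psi W)_-\,d\mu\le4L\delta\,t^2s^dJ(S_{\tau_j}).
$$
Choose $c_*=\min\{1/8,\,c'/(8L)\}$. The negative part is then at most half of the lower bound for the positive part, and (3.2) follows.

In both cases, the balls used in Lemma 6.2 have radius at least $\delta s/(4C_1)$. Taking $c_1$ small enough completes the proof. ∎

## 7. Proof of Theorem 2.3

We translate the origin to an interior point of $\mathcal K$.

### 7.1. The lower bound for the MLE

Let $d\ge5$. In this subsection $c$ and $C$ depend only on $d$. We fix two small constants, first $\varepsilon$ and then $\vartheta$, and put $h=\vartheta n^{-\alpha/\beta}$.

*Step 1: a density with a rounded vertex.* Define
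$$
k_0(y)=2|y|_\infty,\qquad k_1(y)=2+|y|_\infty,\qquad k_2=\max(k_0,k_1).
$$
Let $k_0^\varepsilon$ be the convolution of $k_0$ with a standard mollifier supported in $B(0,\varepsilon/2)$. It is convex and $2$-Lipschitz, it lies within $\varepsilon$ of $k_0$, and its Hessian is at most $C/\varepsilon$. Take
$$
u_0(x)=\gamma+|x|^2+\varepsilon^{-1}h^\beta k_0^\varepsilon(x/h),
$$
where $\gamma$ normalizes $f_0$.

At distance $r$ from the point of tangency, $k_0^\varepsilon$ exceeds its tangent by at most $C\min(r,r^2/\varepsilon)\le Cr^\beta/\varepsilon$. Hence $f_0\in\Sigma(\beta,q,\Lambda_0)$ for all $h\le1$, where $\Lambda_0$ depends on $\varepsilon$ but not on $h$.

From now on we regard $P$ and $\mathbb P_n$ as measures in the variable $y=x/h$. Put
$$
D=[-4,4]^d,\qquad D^+=[-10d,10d]^d,\qquad \pi_0=f_0(0)h^d,\qquad N=n\pi_0 .
$$
Then $N\to\infty$. For large $n$, the density of $P$ lies in $[\pi_0/2,2\pi_0]$ on $D^+$.

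Let $v(y)=\varepsilon h^{-\beta}(\hat u(hy)-\gamma)$ and $\mathcal E=\{\|W\|_{\mathcal K}\le h^\beta\}$. On $\mathcal E$, for large $n$,
$$
|v-k_0|\le C_2\varepsilon\quad\text{on }D^+,\tag{7.1}
$$
where $C_2$ depends only on $d$. We require $C_2\varepsilon\le1$.

*Step 2: a repair that fits the noise.* Divide $[-\frac14,\frac14]^d$ into $K^d$ equal cubes, where $K=\lceil N^{1/d}\rceil$. The expected number of observations in this region is at most $2^{1-d}N\le K^d/16$. By Markov's inequality, at least half of the cubes are empty with probability at least $7/8$.

Inside each empty cube, place a rescaled copy of a fixed smooth non-negative bump, of height $cK^{-2}$. Let $\Gamma$ be the sum of these bumps, with $c$ so small that $\|\nabla^2\Gamma\|\le1/(4d)$. Then $\mathbb P_n\Gamma=0$, and with probability at least $7/8$,
$$
(P-\mathbb P_n)\Gamma\ge c_3\pi_0N^{-2/d},\qquad c_3=c_3(d)>0.\tag{7.2}
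$$

Let $g_0(y)=\frac52+|y|^2/(8d)$, so that $g_0+\Gamma$ is convex. On $\mathcal E$, define
$$
\tilde v=\max(v,\,k_1,\,g_0+\Gamma)\quad\text{on }D .
$$
Direct inspection and (7.1) give four facts:

- $g_0\ge k_1$ for $|y|_\infty\le\frac14$;
- $v\le k_1$ for $|y|_\infty\le1$;
- $g_0\le k_1$ for $1\le|y|_\infty\le4$;
- $v\ge k_1$ for $3\le|y|_\infty\le4$.

Hence $\tilde v=v$ near the boundary of $D$, and $\tilde v$ defines a repair. The function $\Psi=\tilde v-v$ satisfies $0\le\Psi\le C$. On $D$ it decomposes as
$$
\Psi=\Gamma+\Psi_0+\big(\max(v,k_1)-k_2\big)-(v-k_0),\tag{7.3}
$$
where $\Psi_0=(g_0-k_1)_++k_2-k_0$ is deterministic and bounded.

*Step 3: the other terms carry little noise.* First,
$$
\mathbb E\,|(\mathbb P_n-P)(\Psi_0\mathbf 1_D)|\le C\pi_0N^{-1/2}=o(\pi_0N^{-2/d}).
$$
By (7.1), each of the last two terms of (7.3) is, up to sign, of the form $g-k$. Here $k\in\{k_0,k_2\}$, and $g$ is convex with $|g-k|\le C_2\varepsilon$ on $D^+$.

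Both $k_0$ and $k_2$ are affine on each cell cut out by the hyperplanes $y_i=\pm y_j$ ($i\ne j$) and $y_i=\pm2$. Let $\sigma=\varepsilon^{1/3}$, and partition $D$ into deterministic pieces of two kinds.

- The points within distance $\sigma$ of a hyperplane form at most $C$ pieces. Each lies in a rectangular box of volume at most $C\sigma$ whose double is contained in $D^+$. On the double, $g$ and $k$ are convex and bounded by $C$.
- The remaining points form at most $C\sigma^{-d}$ pieces. Each lies in a cube of side $\sigma/(2\sqrt d)$ whose double avoids the hyperplanes. On the double, $g-k$ is convex and bounded by $C_2\varepsilon$.

By Proposition 8.1 below, a piece $E$ in a box $Q$ satisfies $\mathbb EZ(Q,E)\le C\pi_0N^{-2/d}|Q|^{1-2/d}$. Summing over the pieces gives
$$
\mathbb E\sup_g\big|(\mathbb P_n-P)\big((g-k)\mathbf 1_D\big)\big|\le C\pi_0N^{-2/d}\big(\sigma^{1-2/d}+\varepsilon\sigma^{-2}\big)\le C\varepsilon^{1/5}\pi_0N^{-2/d}.
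$$
Fix $\varepsilon$ small in terms of $d$. For large $n$, Markov's inequality then shows that, with probability at least $7/8$, these two suprema and the term in $\Psi_0$ add up to at most $\frac12c_3\pi_0N^{-2/d}$.

*Step 4: conclusion.* Steps 2 and 3 provide an event of probability at least $3/4$. On its intersection with $\mathcal E$,
$$
(P-\mathbb P_n)\Psi\ge\tfrac12c_3\pi_0N^{-2/d}.
$$
Now apply (3.1) to $\psi=-\varepsilon^{-1}h^\beta\Psi$. On $\mathcal E$ we have $f_0-\hat f\le h^\beta f_0$ on $\mathcal K$, and therefore
$$
(P-\mathbb P_n)\Psi\le h^\beta P\Psi\le Ch^\beta\pi_0 .
$$
The two displays force $h^{\beta+2}\ge c\,(nf_0(0))^{-2/d}$. Since $h^{\beta+2}=\vartheta^{\beta+2}n^{-2/d}$ and $f_0(0)\le e^{\Lambda_0}$, this is false for small $\vartheta$. Hence $\Pr(\mathcal E)\le1/4$, which proves item 2. ∎

### 7.2. The minimax lower bounds

We use the two-point and Fano methods (Tsybakov, 2009, Chapter 2). Changing a log-density by $O(h^\beta)$ on a ball of radius $h$ in $\Omega$ changes the normalizing constant by $O(h^{\beta+d})$. It costs $O(h^{2\beta+d})$ in Kullback–Leibler divergence.

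For $\beta=2$, start from $|x|^2$. Add one smooth bump of radius $h$ and height $ch^2$, with $c$ so small that the Hessian stays between $I$ and $3I$. A single bump at the origin, with $h^{d+4}=c/n$, gives the pointwise bound. There are of order $h^{-d}$ disjoint positions for the bump in $\mathcal K$. Using all of them as alternatives, with $h^{d+4}=c\log n/n$, gives the sup-norm bound.

For $\beta<2$, start from $|x|^2+|x|^\beta$. On $B(0,h)$, replace $|x|^\beta$ by $(1-\frac\beta2)h^\beta+\frac\beta2h^{\beta-2}|x|^2$. The result is convex and satisfies (2.1) uniformly in $h$. Its value at the origin has changed by $(1-\frac\beta2)h^\beta$. Taking $h^{2\beta+d}=c/n$ proves item 1. ∎

## 8. Auxiliary results and remaining proofs

### 8.1. The noise in one box

**Proposition 8.1.** *Let $n\ge3$, let $Q$ be a parallelepiped, and let $E\subset Q$ satisfy $P(E)\le\pi$. Then $\mathbb EZ(Q,E)\le C\pi\,\kappa(n\pi)$, where $C$ depends only on $d$.*

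*Proof.* After an affine change of variables, $Q$ is the unit cube. Convex functions bounded by $1$ on $2Q$ are $4$-Lipschitz on $Q$. By Bronshtein (1976), their restrictions to $Q$ have sup-norm metric entropy at most $C\epsilon^{-d/2}$ at scale $\epsilon\le1$.

Condition on the sample, and let $M$ be the number of observations in $E$. For independent Rademacher or standard Gaussian variables $\xi_i$, Dudley's truncated entropy bound gives
$$
\mathbb E_\xi\sup_g\Big|\sum_i\xi_i(g\mathbf 1_E)(X_i)\Big|\le C\inf_{0\le\zeta\le1}\Big\{M\zeta+\sqrt M\Big(1+\int_\zeta^1\epsilon^{-d/4}d\epsilon\Big)\Big\}\le CM\kappa(M).\tag{8.1}
$$
For the last step, take $\zeta=0$ if $d\le3$, and $\zeta=M^{-2/d}$ if $d\ge4$.

The map $M\mapsto M\kappa(M)$ is concave and increasing, and $\mathbb EM\le n\pi$. Symmetrization and Jensen's inequality finish the proof. ∎

**Proof of Lemma 3.3.** We have $P(Q)\le\pi:=Cs^d$, with $C\ge1$. The functions $g\mathbf 1_Q$ are bounded by $1$ and have variance at most $\pi$. By Bousquet's (2002) form of Talagrand's inequality, with probability at least $1-e^{-x}$,
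$$
Z(Q)\le2\,\mathbb EZ(Q)+C\sqrt{\pi x/n}+Cx/n .
$$
Take $x=cns^d\theta^2$ and use Proposition 8.1. For small $c$, the right-hand side is less than $\theta s^d$.

In regression, $Q$ contains at most $2n\pi$ design points, except with probability $e^{-n\pi/3}$. Condition on such a design. By (8.1), the mean of $Z(Q)$ is at most $C\pi\kappa(n\pi)$. Gaussian concentration, with variance parameter at most $C\pi/n$, gives the same conclusion. ∎

### 8.2. Consistency and critical pairs

**Proof of Lemma 3.1.** The Hellinger distance between $\hat f$ and $f_0$ tends to zero in probability, uniformly over all log-concave densities on $\mathbb R^d$. See Kim and Samworth (2016) for $d\le3$ and Carpenter et al. (2018) for general $d$.

It is therefore enough to prove the following deterministic statement. If $e^{-u_{0,j}}\in\Sigma(\beta,q,\Lambda)$, and $e^{-u_j}$ are log-concave densities with $\|e^{-u_j}-e^{-u_{0,j}}\|_1\to0$, then $\sup_{\mathcal K_2}|u_j-u_{0,j}|\to0$.

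The convex functions $u_{0,j}$ are uniformly bounded on $\Omega$. Every subsequence thus has a further subsequence along which $u_{0,j}\to u$ locally uniformly on $\Omega$, and $u_j\to u$ almost everywhere on $\Omega$. Any compact subset of $\Omega$ lies in the convex hull of finitely many points of convergence, so $u_j$ is eventually finite on it.

Finite convex functions that converge on a dense subset of an open convex set converge locally uniformly (Rockafellar, 1970, Theorem 10.8). This proves the statement. ∎

**Proof of Lemma 3.2.** Put $C_q=3/(1-2^{-1/q})$, and choose $\eta\le1$ such that $C_qH(\eta)\le\delta_0$. Start from $z_0=x$ and $t_0=|W(x)|$. If $|W|>2t_j$ somewhere on $B(z_j,3H(t_j))$, let $z_{j+1}$ be such a point and put $t_{j+1}=|W(z_{j+1})|$. Otherwise stop.

Since $t_{i+1}>2t_i$ at each step,
$$
|z_j-x|+3H(t_j)\le3\sum_{i\le j}H(t_i)\le C_qH(t_j).
$$
If $z_j\in\mathcal K_2$, then $t_j\le\eta$. The display then shows that $B(z_j,3H(t_j))\subset B(x,\delta_0)\subset\mathcal K_2$. By induction, all the points remain in $\mathcal K_2$.

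The numbers $t_j$ at least double at each step and are bounded by $\eta$, so the procedure stops. Its last pair is critical and has the required properties. ∎
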